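\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\av}[1]{\big\langle #1\big\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{Harper's beyond square-root conjecture over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Harper conjectured that sums of the M\"obius function twisted by a Dirichlet character typically show better than square-root cancellation, even when their length is an arbitrary fixed power of the conductor. We prove the analogue of this conjecture for quadratic characters over $\F_q[t]$, where $q$ is fixed and large in terms of the power, and we obtain matching lower bounds for all low moments. For the family of all characters to a prime modulus, we prove the conjectured upper bound for lengths up to an explicit power of the modulus exceeding one, whenever $q$ is a power of an odd prime $p$ with $q>4e^2p^2$. Both results are unconditional.
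\end{abstract}

\maketitle

\section{Introduction}

This paper concerns a conjecture of Harper \cite{H2} on the typical size of the M\"obius function twisted by a character. The conjecture predicts that a saving over square-root cancellation, which for short sums is explained by critical multiplicative chaos, persists for sums much longer than the conductor. We prove versions of it over $\F_q[t]$ with $q$ fixed. We state the results first, and then describe the conjecture and what is known about it.

Let $q$ be an odd prime power. Write $\cM_N$ for the set of monic polynomials of degree $N$ in $\F_q[t]$, and $\cH_n$ for the set of square-free elements of $\cM_n$. Each $D\in\cH_n$ gives a quadratic character $\chi_D(f)=(\frac Df)$.

\begin{corollary}\label{cor1}
Let $A\ge1$, and let $q\ge(2A)^{3000}$ be an odd prime power. If $n$ is odd and large in terms of $A$, and $2\le N\le An$, then
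\[
\frac1{|\cH_n|}\sum_{D\in\cH_n}\Big|\sum_{f\in\cM_N}\mu(f)\chi_D(f)\Big|^2\asymp q^N,
\]
whereas
\[
\frac1{|\cH_n|}\sum_{D\in\cH_n}\Big|\sum_{f\in\cM_N}\mu(f)\chi_D(f)\Big|\asymp\frac{q^{N/2}}{(\log N)^{1/4}}.
\]
The implied constants are absolute.
\end{corollary}

For the family of all characters to one modulus we have an upper bound in a shorter range, which still passes the modulus by a fixed power. If $q$ is a power of the odd prime $p$, put
\begin{equation}\label{deltaq}
\delta_q=\frac1p\Big(\frac12-\frac{\log(2ep)}{\log q}\Big).
\end{equation}
This is positive when $q>4e^2p^2$, for instance when $q=3^6$.

\begin{corollary}\label{cor2}
Suppose that $q>4e^2p^2$ and $1\le A<1/(1-\delta_q)$. For every irreducible $Q\in\cM_n$ and all $2\le N\le An$,
\[
\frac1{q^n-1}\sum_{\chi\bmod Q}\Big|\sum_{f\in\cM_N}\mu(f)\chi(f)\Big|\ll_{q,A}\frac{q^{N/2}}{(\log N)^{1/4}}.
\]
\end{corollary}

Harper \cite{H1} showed that the sum of a random multiplicative function up to $x$ has first absolute moment of order $\sqrt x/(\log\log x)^{1/4}$. In \cite{H2} he carried the upper bound over to characters modulo a prime $r$. With the M\"obius function as a weight, his result gives
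\begin{equation}\label{harper}
\frac1{r-1}\sum_{\chi\bmod r}\Big|\sum_{m\le x}\mu(m)\chi(m)\Big|^{2s}\ll\Big(\frac{x}{1+(1-s)\sqrt{\log\log x}}\Big)^s\qquad(0\le s\le1)
\end{equation}
for $3\le x\le r^{1-\varepsilon}$, with a weaker saving as $x$ approaches $r$. He conjectured that \eqref{harper} holds for $x\le r^A$, for every fixed $A$. As is explained in \cite{H2,H3}, the conjecture and its companion for the characters $m^{it}$ would give cancellation of $\mu$ in progressions and intervals containing $o(\sqrt x)$ integers, which is not known even on the Riemann hypothesis. In our results $q^N$ plays the part of $x$, and $q^n$ that of $r$.

The restriction in Harper's theorem is not a technical one. His argument allows any multiplicative weight of modulus one, and for such weights the saving can fail once the length reaches the conductor. For example $\sum_{f\in\cM_{n-1}}\chi_D(f)=q^{(n-1)/2}$ for every $D\in\cH_n$ with $n$ odd. Any proof for longer sums must therefore use a property specific to $\mu$.

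Wang and Xu \cite{WX} deduced the conjecture, with the Liouville function in place of $\mu$, from the Generalized Riemann Hypothesis and a form of the Ratios Conjecture. They also posed a random matrix version, which has been settled by Verreault and Xu \cite{VX}: for a Haar unitary matrix $U$ of size $n$, the mean of $|\tr\Sym^NU|$ tends to zero as $\min(n,N)\to\infty$. This corresponds to a statement over $\F_q[t]$ in which $q\to\infty$ first; see also Gorodetsky \cite{Gor}. For fixed large $q$, Wang \cite{W} proved the Ratios Conjecture for $\cH_n$ at a small fixed distance from the critical line. He deduced that the sums in Corollary \ref{cor1} have a small average when no absolute values are taken. Sharp lower bounds for low moments of short character sums with multiplicative weights are due to Harper \cite{H4}, and sums of Hecke eigenvalues are treated in \cite{HLW,XZ}. We know of no earlier unconditional result of the strength of \eqref{harper}, from above or from below, for sums whose length is an arbitrary power of the conductor.

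Our results have some limitations. They say nothing about the conjecture over the integers. In Corollary \ref{cor1} the field must be large in terms of $A$, as it must in \cite{W}. In Corollary \ref{cor2} the exponent $A$ is always less than $6/5$, and we have no matching lower bound.

We close by describing the ingredients. The arithmetic input for Corollary \ref{cor1} is the uniform homological stability theorem of Miller, Patzt, Petersen and Randal-Williams \cite{MPPRW}, in the framework of Bergstr\"om, Diaconu, Petersen and Westerland \cite{BDPW}. Its use for symmetric powers goes back to \cite{W}. For Corollary \ref{cor2} the input is the theorem of Sawin and Shusterman \cite{SS} on Chowla's conjecture. These give a few moments of our sums, twisted by polynomials in the contributions of the smaller primes. The passage from twisted second moments to upper bounds follows the strategy of \cite{H2,WX}, with a rescaling of a weight used in \cite{VX}. For the lower bound we correlate the sum with a version of itself in which a barrier has been inserted, an idea that Harper uses in \cite{H4}. Our barrier is a bounded analytic function. This lets us approximate it by polynomials of very low degree, and compare its moments directly with those of a branching random walk.

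\section{Preliminaries}

Throughout, $P$ denotes a monic irreducible polynomial, and $|f|=q^{\deg f}$. The number $\pi(d)$ of such $P$ of degree $d$ satisfies $\pi(d)\gg q^d/d$ and
\begin{equation}\label{pnt}
0\le\frac1d-\frac{\pi(d)}{q^d}\le2q^{-d/2}.
\end{equation}
Given a completely multiplicative function $\chi$ with $|\chi|\le1$, set
\[
S(N)=q^{-N/2}\sum_{f\in\cM_N}\mu(f)\chi(f),\qquad
Y_k=-\frac1{\sqrt{kq^k}}\sum_{d\mid k}d\sum_{\deg P=d}\chi(P)^{k/d}.
\]
Writing $z_P=z^{\deg P}/\sqrt{|P|}$, we have the identity of formal power series
\begin{equation}\label{gen}
\sum_{N\ge0}S(N)z^N=\prod_P(1-\chi(P)z_P)=\exp\Big(\sum_{k\ge1}\frac{Y_k}{\sqrt k}z^k\Big).
\end{equation}
Let $F_y(z)$ be the part of this product with $\deg P\le y$.

By the \emph{quadratic family} we mean the characters $\chi_D$ with $D\in\cH_n$. By the \emph{full family} we mean all characters modulo an irreducible $Q\in\cM_n$. The average over the family under discussion is written $\langle\,\cdot\,\rangle$. The two corollaries are special cases of the following results.

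\begin{theorem}\label{thm1}
Let $A\ge1$, let $q\ge(2A)^{3000}$ be an odd prime power, and let $n$ be odd and large in terms of $A$. In the quadratic family, for $1\le N\le An$ and $0<s\le1$,
\[
\av{|S(N)|^{2s}}\asymp\Big(\frac1{1+(1-s)\sqrt{\log N}}\Big)^s,
\]
with absolute implied constants.
\end{theorem}

\begin{theorem}\label{thm2}
Let $q>4e^2p^2$ be a power of the odd prime $p$, and let $1\le A<1/(1-\delta_q)$. In the full family, for $1\le N\le An$ and $0<s\le1$,
\[
\av{|S(N)|^{2s}}\ll_{q,A}\Big(\frac1{1+(1-s)\sqrt{\log N}}\Big)^s.
\]
\end{theorem}

In statements about the full family, implied constants and the meaning of ``large'' may depend on $q$ and $A$. Elsewhere they are absolute unless we indicate otherwise.

Each family has a random model, in which $\chi$ is replaced by a completely multiplicative function $X$ with independent values $X(P)$. In the \emph{Steinhaus model}, for the full family, $X(P)$ is uniform on the unit circle. In the \emph{quadratic model}, $X(P)$ is $0$ with probability $1/(|P|+1)$, and is otherwise $\pm1$ with equal probability. The symbol $\E$, and the norm $\|\cdot\|_u$ of a random variable, refer to the model. Put $\nu_P=\E[|X(P)|^2]=1+O(1/|P|)$. In both models the $X(f)$ with $f$ square-free are orthogonal, so $\E[|S(N)|^2]\le1$.

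In the quadratic model, conditioning on the $|X(P)|$ and applying Bonami's inequality \cite{Bon} gives
\begin{equation}\label{bonami}
\Big\|\sum_f\alpha_fX(f)\Big\|_4^2\le\sum_f3^{\omega(f)}\alpha_f^2.
\end{equation}
Here the $\alpha_f$ are real, the sums are over finitely many square-free $f$, and $\omega(f)$ is the number of prime factors of $f$.

\begin{lemma}\label{lembasic}
Suppose that $y\ge1$ and $|z|=1$, or that $y\ge10$ and $|z|\le e^{1/y}$. In either model,
\begin{equation}\label{logF}
\log|F_y(z)|=\Re\sum_{k\le y}\frac{Y_k}{\sqrt k}z^k+O(1),
\end{equation}
and $\|F_y(z)^{\pm1}\|_u\le(2y)^{O_u(1)}$. Moreover, for all $u\ge1$ and all complex $\alpha_k$,
\begin{equation}\label{subg}
\Big\|\sum_k\alpha_kY_k\Big\|_u\ll\sqrt u\Big(\sum_k|\alpha_k|^2\Big)^{1/2}+\sum_k\frac{|\alpha_k|}{\sqrt k}.
\end{equation}
\end{lemma}

\begin{proof}
For $\deg P\le y$ we have $|z_P|\le\min(2/3,e|P|^{-1/2})$. The error in \eqref{logF} is at most the sum of $|z_P|^r$ over $\deg P\le y<r\deg P$. The terms with $r=2$ contribute $\ll\sum_{y/2<d\le y}1/d$, and the others $\ll\sum_P|P|^{-3/2}$. Both are bounded. Next,
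\[
Y_k=-\sqrt k\,q^{-k/2}\sum_{\deg P=k}X(P)+O(k^{-1/2}),
\]
and $k\pi(k)\le q^k$. The remaining claims now follow from Hoeffding's inequality.
\end{proof}

Given an integer $K\ge10$, write
\[
F_K(z)=\sum_{m\ge0}a(m)z^m,\qquad\prod_{\deg P>K}(1-X(P)z_P)=\sum_{j\ge0}R(j)z^j,
\]
and put $R(j)=0$ for $j<0$. Then
\begin{equation}\label{conv}
S(N)=\sum_{m\ge0}a(m)R(N-m).
\end{equation}
The $R(j)$ are orthogonal, and independent of the $X(P)$ with $\deg P\le K$. Put $r(j)=\E[|R(j)|^2]\le1$.

\begin{lemma}\label{lemrough}
There is a number $r_\infty\asymp1/K$ such that $r(j)=r_\infty+O(K^4e^{-j/K})$ for all $j\ge0$.
\end{lemma}

\begin{proof}
With $v_P=z^{\deg P}/|P|$ we have $\prod_P(1-v_P)=1-z$, and so
\[
(1-z)\sum_{j\ge0}r(j)z^j=\prod_{\deg P\le K}(1-v_P)\prod_{\deg P>K}(1+\nu_Pv_P)(1-v_P).
\]
The factors of the second product are $1+O(e^{2\deg P/K}|P|^{-2})$ for $|z|\le e^{1/K}$. The right side is therefore holomorphic in this disc, and is $\ll\exp(e\sum_{d\le K}1/d)\ll K^3$ there. Its value $r_\infty$ at $z=1$ is $\asymp1/K$ by \eqref{pnt}. Since $r(j)$ is the sum of its Taylor coefficients up to the $j$-th, Cauchy's estimate gives the lemma.
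\end{proof}

In the families we can average only polynomials. The next lemma will reduce analytic weights to this case. The \emph{height} of a polynomial means the sum of the absolute values of its coefficients.

\begin{lemma}\label{lempoly}
Let $d$ be large. Suppose that $\Phi:\R^d\to\R$ extends holomorphically to a neighborhood of the tube $\max_j|\Im x_j|\le d^{-2}$, and that $|\Phi|\le1$ on this tube. Then there are real polynomials $G$ and $\Delta$, of degree at most $2d^{11}$ and height at most $\exp(d^{12})$, such that $|\Phi-G|\le\Delta$ on $\R^d$. Moreover, if $x$ is a random vector with $\|x_j\|_v\ll\sqrt v$ for all $j$ and all $v\ge1$, then $\|\Delta(x)\|_u\ll_ue^{-d^2}$ for every $u\ge1$.
\end{lemma}

\begin{proof}
Put $\ell=2d^{11}$ and $\tau=1/(2d^8)$. The function $\Phi(d^6\cos t_1,\dots,d^6\cos t_d)$ is holomorphic and bounded by $1$ for $|\Im t_j|\le\tau$. Its Fourier series gives an expansion in Chebyshev polynomials on the cube $[-d^6,d^6]^d$,
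\[
\Phi(x)=\sum_{m_1,\dots,m_d\ge0}\alpha_m\prod_jT_{m_j}(x_j/d^6),\qquad|\alpha_m|\le2^de^{-\tau|m|},
\]
where $|m|=\sum m_j$. Note that $\sum_m2^de^{-\tau|m|/2}\le\Gamma:=(8/\tau)^d=\exp(O(d\log d))$.

Let $G$ consist of the terms with $|m|\le\ell$. On the cube, $|\Phi-G|\le\Gamma e^{-\tau\ell/2}=\Gamma e^{-d^3/2}$. Off the cube, the bound $|T_k(t)|\le(2\max(1,|t|))^k$ gives $|G(x)|\le\Gamma\max_j(2x_j/d^6)^\ell$. We may therefore take
\[
\Delta(x)=\Gamma e^{-d^3/2}+2\Gamma\sum_{j\le d}(2x_j/d^6)^\ell.
\]
Since $T_k$ has height at most $3^k$, both heights are as claimed. Finally
\[
\|(2x_j/d^6)^\ell\|_u=(2\|x_j\|_{u\ell}/d^6)^\ell\le\big(O(\sqrt{u/d})\big)^\ell\ll_ue^{-\ell},
\]
which gives the last assertion.
\end{proof}

We shall also replace the model by a Gaussian one, losing only a constant factor. Call a positive $C^3$ function $\Phi$ on a real normed space \emph{tame} if its derivatives satisfy
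\[
|D^k\Phi(x)[v_1,\dots,v_k]|\ll\Phi(x)\|v_1\|\cdots\|v_k\|\qquad(k=1,2,3).
\]
This implies that $\Phi(x+v)=\Phi(x)e^{O(\|v\|)}$. Any positive combination (sum or integral) of exponentials of linear functionals of bounded norm is tame. So are bounded real powers of tame functions, and products of boundedly many of them.

Let $K\ge10$ be an integer, let $1\le\rho\le e^{1/K}$, and partition $\{1,\dots,K\}$ into intervals $I_1,\dots,I_J$. In the Steinhaus model let $\kappa=0$, and let the $Z_d$ be independent complex Gaussians, rotation invariant with $\E[|Z_d|^2]=1$. In the quadratic model let $\kappa=1$, and let the $Z_d$ be independent standard real Gaussians. With $z=\rho e^{i\theta}$, define
\begin{equation}\label{fields}
u_j(\theta)=\sum_{\deg P\in I_j}\log|1-X(P)z_P|^2,\qquad
g_j(\theta)=\Re\sum_{d\in I_j}\Big(\frac{2Z_dz^d}{\sqrt d}-\frac{\kappa z^{2d}}d\Big).
\end{equation}
We regard $\mathbf u=(u_j)$ and $\mathbf g=(g_j)$ as $J$-tuples of continuous functions of $\theta$, with the norm $\sum_j\sup_\theta|x_j(\theta)|$.

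\begin{lemma}\label{lemgauss}
If $\Phi$ is tame, then $\E[\Phi(\mathbf u)]\asymp\E[\Phi(\mathbf g)]$.
\end{lemma}

\begin{proof}
We use Lindeberg's replacement method, keeping track of relative errors. The prime $P$ contributes to one coordinate of $\mathbf u$ the function
\[
\xi_P=-2\Re(X(P)z_P)-\Re(X(P)^2z_P^2)+O(|P|^{-3/2}).
\]
Compare it with $\gamma_P=2\Re(Z_Pz_P)-\kappa\Re(z_P^2)$, where the $Z_P$ are independent copies of $Z_1$. We have $\E[X(P)]=0$ and $\E[X(P)^2]=\kappa+O(1/|P|)$. Viewed as vectors in $\R^2$, the variables $X(P)$ and $Z_P$ have the same covariance matrix up to $O(1/|P|)$. Taylor's formula thus gives, for every fixed $x$,
\[
\E[\Phi(x+\xi_P)]-\E[\Phi(x+\gamma_P)]\ll\Phi(x)|P|^{-3/2}.
\]
Both expectations are $\asymp\Phi(x)$, so their ratio is $\exp(O(|P|^{-3/2}))$. Replacing the $\xi_P$ by the $\gamma_P$ one at a time therefore changes $\E[\Phi(\mathbf u)]$ by a bounded factor.

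Now let $\eta_d=1/d-\pi(d)/q^d$. Adding an independent copy of $\Re(2\sqrt{\eta_d}Z_dz^d-\kappa\eta_dz^{2d})$ for each $d\le K$ produces the law of $\mathbf g$. By \eqref{pnt}, the $d$-th addition changes the expectation by a factor $\exp(O(q^{-d/4}))$.
\end{proof}

Finally we quote two facts about Gaussian variables. The first is \cite[Proposition 3.2]{SZ}. The second is \cite[Probability Result 1]{H1}, in the form given in \cite[Lemma 2.3]{SZ}.

\begin{lemma}[Soundararajan and Zaman]\label{lemSZ}
Let the $Z_d$ be the complex Gaussians above. Uniformly for $K\ge1$, $1\le\rho\le e^{1/K}$ and $\frac12\le s\le1$,
\[
\E\Big[\Big(\frac1K\int_0^{2\pi}\exp\Big(2\Re\sum_{d\le K}\frac{Z_d\rho^de^{id\theta}}{\sqrt d}\Big)\frac{d\theta}{2\pi}\Big)^s\Big]\ll\Big(\frac1{1+(1-s)\sqrt{\log K}}\Big)^s.
\]
\end{lemma}

\begin{lemma}[Harper]\label{lemballot}
Let $U_j$ be a random walk whose steps are independent centered Gaussians of variance $2$. If $B\ge1$, $J\ge1$ and $|h(j)|\le10\log j$, then
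\[
\P\big(U_j\le B+h(j)\text{ for all }1\le j\le J\big)\asymp\min(1,B/\sqrt J).
\]
\end{lemma}

The rest of the paper has two parts. Sections \ref{secup}--\ref{secchaos} prove the upper bounds in both theorems. Sections \ref{seclow}--\ref{secfourth} prove the lower bound in Theorem \ref{thm1}.

\bigskip
\begin{center}{\bf Part I: The upper bounds of Theorems \ref{thm1} and \ref{thm2}}\end{center}

\section{Deducing the upper bounds from two propositions}\label{secup}

Consider a polynomial $G$ in the variables $\Re Y_k$ and $\Im Y_k$. Assign weight $k$ to these two variables, and let the \emph{weight} of $G$ be the largest total weight of one of its monomials. All the arithmetic that we need is contained in the following statement.

\begin{proposition}\label{proptwist}
{\rm(a)} Assume the hypotheses of Theorem \ref{thm1}. If $G$ has weight at most $n/\log n$ and height at most $e^{n/2}$, and $0\le N_1,\dots,N_4\le2An$, then
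\[
\big|\av{G\,S(N_1)\cdots S(N_4)}-\E[G\,S(N_1)\cdots S(N_4)]\big|\le e^{-n/2}.
\]
{\rm(b)} Assume the hypotheses of Theorem \ref{thm2}, with $N$ large. If $G$ has weight at most $\sqrt N$ and height at most $e^{\sqrt N}$, then $\langle G\rangle=\E[G]$ and
\[
\av{G\,|S(N)|^2}=\E[G\,|S(N)|^2]+O(e^{-\sqrt N}).
\]
\end{proposition}

As $S(0)=1$, part (a) includes products of fewer than four sums. Since $n$ is large in terms of $A$ there, we also have
\begin{equation}\label{ranges}
\sqrt N\le n/2\qquad\text{and}\qquad N/(\log N)^2\le n/\log n\qquad(8\le N\le An).
\end{equation}

The second proposition concerns the following function of $Y_1,\dots,Y_K$:
\[
V_K=\frac1K\int_0^{2\pi}\exp\Big(2\Re\sum_{k\le K}\frac{Y_k}{\sqrt k}e^{k/K+ik\theta}\Big)\frac{d\theta}{2\pi}.
\]

\begin{proposition}\label{propchaos}
In either model, for integers $K\ge10$ and $\frac12\le s\le1$,
\[
\E[V_K^s]\ll\Big(\frac1{1+(1-s)\sqrt{\log K}}\Big)^s.
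\]
\end{proposition}

We now deduce the upper bounds. Taking $G=1$ in Proposition \ref{proptwist} gives $\langle|S(N)|^2\rangle\ll1$; for bounded $N$ in the full family this is trivial. By H\"older's inequality we may therefore assume that $N$ is large and $\frac12\le s<1$.

Put $K_0=\lfloor N^{1/30}\rfloor$ and $V=V_{K_0}$, and use \eqref{conv} with $K=K_0$. We have $r(N-m)\ll e^{2m/K_0}/K_0$ for all $m\ge0$. This follows from Lemma \ref{lemrough} when $m\le N/2$, and from $r\le1$ otherwise. Parseval's identity and \eqref{logF} then give
\begin{equation}\label{condvar}
\E\big[|S(N)|^2\bigm|X(P),\ \deg P\le K_0\big]=\sum_m|a(m)|^2r(N-m)\ll V.
\end{equation}

For $\lambda>0$, define the weight $W=1/(1+V/\lambda)$. It satisfies
\begin{equation}\label{WV}
WV=\lambda(1-W)\le\min(V,\lambda).
\end{equation}
Regard $W$ as a function of the $d=2K_0$ variables $\Re Y_k$ and $\Im Y_k$. If these are given imaginary parts of size at most $d^{-2}$, the exponent in the definition of $V$ has imaginary part at most $e/K_0$ in absolute value. Then $\Re V>0$ and $|W|\le1$. Lemma \ref{lempoly} thus supplies polynomials $G_W$ and $\Delta_W$ with
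\begin{equation}\label{sandwich}
|W-G_W|\le\Delta_W,\qquad\|\Delta_W\|_u\ll_ue^{-K_0^2},
\end{equation}
the second bound coming from \eqref{subg}. They have weight $O(N^{2/5})$ and height $\exp(O(N^{2/5}))$, so Proposition \ref{proptwist} applies to them in either family. Hence
\[
\av{W|S(N)|^2}\le\av{(G_W+\Delta_W)|S(N)|^2}\le\E\big[(W+2\Delta_W)|S(N)|^2\big]+O(e^{-\sqrt N}).
\]
Now use \eqref{condvar}, and note that $\E[\Delta_WV]\ll e^{-K_0}$ because $\|V\|_2\le K_0^{O(1)}$ by Lemma \ref{lembasic}. Treating $1-W$ in the same way, we obtain
\begin{equation}\label{twobounds}
\av{W|S(N)|^2}\ll\E[WV]+e^{-K_0},\qquad\av{1-W}\ll\E[1-W]+e^{-K_0},
\end{equation}
uniformly in $\lambda$. Since $\min(x,\lambda)\le Wx+(1-W)\lambda$, it follows from \eqref{WV} that
\begin{equation}\label{minbound}
\av{\min(|S(N)|^2,\lambda)}\ll\E[\min(V,\lambda)]+(1+\lambda)e^{-K_0}.
\end{equation}

To finish, we insert $x=|S(N)|^2$ in the identity
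\[
x^s=s(1-s)\int_0^\infty\min(x,\lambda)\lambda^{s-2}\,d\lambda
\]
and average. We bound the minimum by $\lambda$ when $\lambda<1/K_0$, and by $x$ when $\lambda>K_0$. In between we use \eqref{minbound}. This gives
\[
\av{|S(N)|^{2s}}\ll\E[V^s]+K_0^{-s}+K_0^{s-1}.
\]
Here $K_0^{s-1}\le1/(1+(1-s)\log K_0)$ and $\log K_0\asymp\log N$. Proposition \ref{propchaos} now yields Theorem \ref{thm2} and the upper bound in Theorem \ref{thm1}.

\section{Proof of Proposition \ref{proptwist}}

\subsection*{The quadratic family}
For $D\in\cH_n$ with $n=2g+1$, Weil's theorem gives a conjugacy class $\Theta_D$ in $\mathrm{USp}(2g)$ such that the series \eqref{gen} equals $\det(1-z\Theta_D)^{-1}$. Thus
\[
S(N)=\tr\Sym^N\Theta_D,\qquad\sqrt k\,Y_k=\tr\Theta_D^k.
\]
For a partition $\lambda$ with at most $g$ parts, let $\mathrm{sp}_\lambda$ be the corresponding irreducible character of $\mathrm{Sp}_{2g}$, and let $d_\lambda(n)$ be its dimension. The Grothendieck--Lefschetz formula reads
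\[
q^{-n}\sum_{D\in\cH_n}\mathrm{sp}_\lambda(\Theta_D)=\sum_{j\ge0}(-1)^j\tr\big(\mathrm{Frob}_q\mid H_j(n,\lambda)\big).
\]
Here $H_j(n,\lambda)$ is the homology of the space of monic square-free polynomials of degree $n$ over $\overline\F_q$, with coefficients in the weight zero local system attached to $\lambda$. We use three known facts about these groups.
\begin{enumerate}
\item[(i)] The eigenvalues of Frobenius on $H_j(n,\lambda)$ have modulus at most $q^{-j/2}$, by Deligne's theorem.
\item[(ii)] We have $\sum_j\dim H_j(n,\lambda)\le2^nd_\lambda(n)$, by \cite[Lemma 11.3.13]{BDPW}.
\item[(iii)] For every $\lambda$ and all $j\le(n-35)/34$ there is a Frobenius-equivariant isomorphism $H_j(n,\lambda)\cong H_j(n+2,\lambda)$.
\end{enumerate}
The range in (iii) is \cite[Theorem 1.4 and Proposition 1.5]{MPPRW}. The comparison with the homology of braid groups and the compatibility with Frobenius are established in \cite{BDPW}; see also Axioms L, B and S in \cite{W}. Together these facts give
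\begin{multline}\label{step}
\Big|q^{-n-2}\sum_{D\in\cH_{n+2}}\mathrm{sp}_\lambda(\Theta_D)-q^{-n}\sum_{D\in\cH_n}\mathrm{sp}_\lambda(\Theta_D)\Big|\\
\le q^{-(n-35)/68}\big(2^nd_\lambda(n)+2^{n+2}d_\lambda(n+2)\big).
\end{multline}

The $Y_k$ are real, so it suffices to show that $|\langle\Psi\rangle-\E[\Psi]|\le e^{-n}$ for
\[
\Psi=S(N_1)\cdots S(N_4)\prod_{i\le t}\sqrt{k_i}\,Y_{k_i},\qquad m:=k_1+\dots+k_t\le\frac n{\log n}.
\]
We may assume that $n\ge70$, so that $m+4\le g$. We shall study $\Psi$ on $\cH_{n'}$ for every odd $n'=2g'+1\ge n$. There it is a virtual character of $\mathrm{Sp}_{2g'}$ evaluated at $\Theta_D$.

By the Frobenius character formula, the product of the power sums of degrees $k_1,\dots,k_t$ equals $\sum_\nu c_\nu s_\nu$. Here $\nu$ runs over partitions of $m$, and $s_\nu$ is the Schur function. The coefficient $c_\nu$ is a character value of the symmetric group, so $|c_\nu|$ is at most the multiplicity of $s_\nu$ in the $m$-th tensor power of the standard representation. By Pieri's rule, multiplying $s_\nu$ by the characters of four symmetric powers gives a sum of Schur functions indexed by partitions with at most $m+4\le g$ parts. For such partitions, Littlewood's restriction rule (see \cite{HTW}) gives a decomposition into characters $\mathrm{sp}_\lambda$, with at most $g$ parts, which is the same for all $g'\ge g$.

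Hence $\Psi=\sum_\lambda b_\lambda\,\mathrm{sp}_\lambda(\Theta_D)$, with coefficients $b_\lambda$ independent of $n'$. Comparing with the tensor product of the four symmetric powers and the $m$-th tensor power, we find that
\[
\sum_\lambda|b_\lambda|d_\lambda(n')\le(n')^m\prod_{i=1}^4\binom{N_i+n'}{n'}\le e^{n'}(3eA)^{4n'},
\]
where we used $m\le n'/\log n'$. Note that $2e(3eA)^4\le(2A)^{15}$ and $|\cH_{n'}|=q^{n'}(1-1/q)$. By \eqref{step}, the averages of $\Psi$ over $\cH_{n'}$ and $\cH_{n'+2}$ therefore differ by at most
\[
3q^{-n'/136}(2A)^{15(n'+2)}\le e^{-2n'}.
\]

Finally, $\Psi$ is a fixed finite linear combination of values $\chi_D(f)$. As $n'\to\infty$, the average of $\chi_D(f)$ over $\cH_{n'}$ tends to $\prod_{P\mid f}|P|/(|P|+1)$ if $f$ is a square, and to $0$ otherwise (see \cite[Lemma 3]{AK}). This limit is $\E[X(f)]$, so the average of $\Psi$ tends to $\E[\Psi]$. Summing the differences over odd $n'\ge n$ proves part (a).

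\subsection*{The full family}
Choose $\delta$ with $1-1/A<\delta<\delta_q$. The case of two linear forms in \cite[Theorem 4.5]{SS} shows that there is $\eta>0$ for which
\begin{equation}\label{chowla}
\sum_{v\in\cM_d}\mu(f_1+b_1v)\mu(f_2+b_2v)\ll q^{(1-\delta)d},
\end{equation}
uniformly for monic $f_i$ and $b_i$ with
\[
\deg b_i\le\eta d,\qquad\deg f_i\le(1+\eta)d,\qquad\deg f_i\ne d+\deg b_i,\qquad f_1/b_1\ne f_2/b_2.
\]
Indeed, take the parameter $\beta$ of that theorem to be $p\delta$. As $\eta\to0$, its condition on $q$ becomes $q>(2ep)^{2/(1-2p\delta)}$, which is equivalent to $\delta<\delta_q$.

Expanding the $Y_k$, we may write $G$ as a linear combination of terms $\chi(a)\overline{\chi(b)}$, with $a$ and $b$ monic of degree at most $\sqrt N<n$. The coefficients have absolute values summing to $\exp(O(\sqrt N))$. Orthogonality gives $\langle G\rangle=\E[G]$. For the other claim, it is enough to prove it for one such term with an error that is exponentially small in $N$. We have
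\[
\av{\chi(a)\overline{\chi(b)}|S(N)|^2}=q^{-N}\sum_h\ \sum_{\substack{f,g\in\cM_N\\af-bg=hQ}}\mu(f)\mu(g)+O(q^{N-2n}).
\]
The error term accounts for pairs with $Q\mid f$ and $Q\mid g$, and is acceptable because $A<6/5$. The term $h=0$ is exactly $\E[X(a)\overline{X(b)}|S(N)|^2]$.

Fix $h\ne0$, and let $d=N-1-\max(\deg a,\deg b)$. The set of solutions $(f,g)$ has at most $q^N$ elements, and is invariant under adding $(bv,av)$ with $\deg v\le d$. Split it into orbits of the subgroup where $\deg v<d$. Each orbit may be written as $\{(f_1+bv,f_2+av):v\in\cM_d\}$, where $(f_1,f_2)$ is itself a solution. Thus $f_1$ and $f_2$ are monic of degree $N$, and $f_1/b\ne f_2/a$. Applying \eqref{chowla} to each orbit shows that the inner sum is $\ll q^{N-\delta d}$.

At most $q^{N+\sqrt N-n+1}$ values of $h$ occur. The terms with $h\neq0$ therefore contribute
\[
\ll q^{(1-\delta)N-n+O(\sqrt N)}\le q^{-(\delta-1+1/A)N+O(\sqrt N)},
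\]
which is exponentially small. This proves part (b). \qed

\section{Proof of Proposition \ref{propchaos}}\label{secchaos}

Use \eqref{fields} with $J=1$ and $\rho=e^{1/K}$. By \eqref{logF} we have $V_K\asymp K^{-1}\int e^{u_1(\theta)}d\theta$. The function $x\mapsto(\int e^{x(\theta)}d\theta)^s$ is tame, so Lemma \ref{lemgauss} allows us to replace $u_1$ by $g_1$. In the Steinhaus model the result is now Lemma \ref{lemSZ}.

For the quadratic model, let $\Gamma(\theta)=g_1(\theta)-\E[g_1(\theta)]$. A direct calculation shows that, in both models,
\[
e^{g_1(\theta)}=\exp\Big(\sum_{d\le K}\frac{\rho^{2d}}d\Big)\exp\Big(\Gamma(\theta)-\tfrac12\E[\Gamma(\theta)^2]\Big),
\]
and that
\[
\E[\Gamma(\theta)\Gamma(\theta')]=2\sum_{d\le K}\frac{\rho^{2d}}d\big(\cos d(\theta-\theta')+\kappa\cos d(\theta+\theta')\big).
\]
We have $\rho^{2d}=1+O(d/K)$, and the sums $\sum_{d\le K}\cos(d\phi)/d$ are bounded below by an absolute constant. So the covariance for $\kappa=1$ is at least that for $\kappa=0$, minus an absolute constant $C$.

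Add to the field with $\kappa=1$ an independent centered Gaussian of variance $C$, constant in $\theta$. This multiplies the $s$-th moment of $\int\exp(\Gamma-\frac12\E[\Gamma^2])\,d\theta$ by $e^{-Cs(1-s)/2}\asymp1$. Kahane's convexity inequality \cite{Kah} states that the expectation of a concave function of this integral can only decrease when the covariance is increased pointwise. Applying it to $x\mapsto x^s$ reduces the quadratic case to the Steinhaus case. \qed

\bigskip
\begin{center}{\bf Part II: The lower bound of Theorem \ref{thm1}}\end{center}

\section{Deducing the lower bound from two propositions}\label{seclow}

From now on we work with the quadratic family and its model, where $S(N)$ and $Y_k$ are real. The primes of degree $N$ alone show that $\E[S(N)^2]\gg1/N$, and \eqref{bonami} gives $\E[S(N)^4]\le9^N$. For bounded $N$, the lower bound thus follows from Proposition \ref{proptwist}(a) and the Paley--Zygmund inequality.

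Let $N$ be large, and put
\[
L=\log N,\qquad J=\lfloor L-L^{1/4}\rfloor,\qquad K=\lfloor e^J\rfloor,\qquad M=\lfloor N/L^2\rfloor.
\]
Thus $N/K\asymp\exp(L^{1/4})$, which exceeds any fixed power of $L$. The notation of \eqref{conv} will refer to this value of $K$. Let $I_1=\{1,2\}$, and for $2\le j\le J$ let $I_j$ be the set of integers in $(e^{j-1},e^j]$. Let $1\le B\le\sqrt J$ be a parameter, and write $\sigma^2=B/\sqrt J$.

\begin{definition}
Put $h_j=4\log j$ for $1\le j<J$, and $h_J=J^{1/3}$. For $x\in\R^J$ define
\[
\beta(x)=\Big(1+\sum_{j\le J}\exp(x_1+\dots+x_j-2j-B+h_j)\Big)^{-1}.
\]
Let $x_j(\theta)=2\sum_{k\in I_j}Y_k\cos(k\theta)/\sqrt k$, and write $\beta_\theta=\beta(x(\theta))$.
\end{definition}

The factor $\beta_\theta$ is small once some partial sum passes the barrier $2j+B-h_j$. The primes of degree greater than $K$ meet no barrier, and the large value of $h_J$ is there to compensate for this.

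Let $I=[\pi/4,3\pi/4]$. For $\theta,\theta'\in I$, let $m=m(\theta,\theta')$ be the largest integer in $[1,J]$ with $|\theta-\theta'|\le e^{2-m}$.

\begin{proposition}\label{propbarrier}
For $\theta,\theta'\in I$ we have $\E[\beta_\theta|F_K(e^{i\theta})|^2]\asymp K\sigma^2$, and
\[
\E\big[\beta_\theta\beta_{\theta'}|F_K(e^{i\theta})F_K(e^{i\theta'})|^2\big]\ll K^2\,\frac{e^{m+B-h_m/2}}{J-m+1}.
\]
\end{proposition}

\begin{proposition}\label{propfourth}
Let $c(z)=\sum_{|k|\le3M}c_kz^k$ have fixed real coefficients. Then
\[
\E\Big[\Big(\sum_kc_kR(N-k)\Big)^4\Big]\ll\Big(\frac1K\int_0^{2\pi}|c(e^{i\theta})|^2d\theta\Big)^2+\frac{(N/K)^4}{K^3}\int_0^{2\pi}|c(e^{i\theta})|^4d\theta.
\]
\end{proposition}

Granting these, we construct a quantity $T$ which correlates with $S(N)$, has a controlled fourth moment, and can be averaged over the family. First put
\[
\widetilde V=\frac1K\int_I\beta_\theta|F_K(e^{i\theta})|^2d\theta.
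\]
The pairs $(\theta,\theta')$ with a given value of $m$ have measure $\ll e^{-m}$. So Proposition \ref{propbarrier} gives
\begin{equation}\label{Vtilde}
\E[\widetilde V]\ll\sigma^2,\qquad\E[\widetilde V^2]\ll e^B\sum_{m\le J}\frac{e^{-h_m/2}}{J-m+1}\ll\frac{e^B}J.
\end{equation}

\subsection*{The test function}
On the tube $\max_j|\Im x_j|\le J^{-2}$ we have $\Re(1/\beta)\ge1$. Let $G$ be the polynomial approximation to $\beta$ given by Lemma \ref{lempoly} with $d=J$. Then $G(x(\theta))$ is an even trigonometric polynomial of degree at most $2J^{11}K\le M$.

Let $\psi$ be the convolution of the indicator function of $\pm[\pi/3,2\pi/3]$ with the probability density on the circle proportional to $\cos^{2M}(\theta/2)$. This is an even trigonometric polynomial of degree at most $M$, with $0\le\psi\le1$. It is at least $\frac12$ on $[2\pi/5,3\pi/5]$, and at most $e^{-L^2}$ outside $\pm I$. Define real numbers $t_\ell$ and $T$ by
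\[
\psi(\theta)G(x(\theta))=\sum_{|\ell|\le2M}t_\ell e^{i\ell\theta},\qquad T=\sum_{|\ell|\le2M}t_\ell\,S(N-\ell).
\]
These make sense both in the family and in the model. Each $x_j(\theta)$ is a linear form in the $Y_k$ of height at most $4\sqrt K$. So each $t_\ell$ is a polynomial in the $Y_k$ of weight at most $2J^{11}K$ and height at most $\exp(L^{13})$.

\subsection*{Moments in the model}
Call a random variable \emph{moderate} if each of its $L^u$ norms is at most $N^{O_u(1)}$. Call it \emph{negligible} if each of these norms is $\ll_{u,C}N^{-C}$ for every $C$. A moderate variable times a negligible one is negligible, and so is a sum of $N^{O(1)}$ uniformly negligible variables.

By Lemma \ref{lembasic} and Cauchy's formula, the values $F_K(z)$ with $|z|\le e^{1/K}$ are moderate, and so are $S(j)$ and $R(j)$ for $j\le2N$. Cauchy's formula on the circle $|z|=e^{1/K}$ also shows that $\sum_{k>M}|a(k)|$ is negligible, since $M/K\ge L^2$. By \eqref{subg} and Lemma \ref{lempoly}, the difference $G(x(\theta))-\beta_\theta$ is negligible, uniformly in $\theta$.

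Now put
\[
c(z)=\sum_kc_kz^k=\Big(\sum_{|\ell|\le2M}t_\ell z^\ell\Big)\Big(\sum_{0\le k\le M}a(k)z^k\Big).
\]
This depends only on the $X(P)$ with $\deg P\le K$. Writing $\approx$ for equality up to a negligible term, uniformly in $\theta$, we have
\begin{equation}\label{approx}
\begin{gathered}
S(N)\approx\sum_{0\le k\le M}a(k)R(N-k),\qquad T\approx\sum_kc_kR(N-k),\\
c(e^{i\theta})\approx\ind_{\pm I}(\theta)\psi(\theta)\beta_\theta F_K(e^{i\theta}).
\end{gathered}
\end{equation}
Lemma \ref{lemrough} gives $r(N-k)\approx r_\infty\asymp1/K$ for $|k|\le3M$.

Condition on the primes of degree at most $K$. Orthogonality of the $R(j)$, Parseval's identity and \eqref{Vtilde} give
\begin{equation}\label{T2}
\E[T^2]\ll\E[\widetilde V]+N^{-1}\ll\sigma^2.
\end{equation}
Similarly, Proposition \ref{propfourth} and the case $\theta=\theta'$ of Proposition \ref{propbarrier} give
\begin{align}
\E[T^4]&\ll\E[\widetilde V^2]+\frac{(N/K)^4}{K^3}\int_I\E\big[\beta_\theta^2|F_K(e^{i\theta})|^4\big]d\theta+N^{-1}\notag\\
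&\ll\frac{e^B}J+e^B\exp\big(4L^{1/4}-\tfrac12J^{1/3}\big)\ll e^B\sigma^4.\label{T4}
\end{align}

\subsection*{The correlation}
Let $V=V_{K_0}$ and $W=1/(1+V/\lambda)$ be as in Section \ref{secup}. Take $\lambda=e^{B'}/\sqrt J$, where $B'=B+C_0$ and $C_0$ is a large absolute constant. Apply \eqref{WV} and Proposition \ref{propchaos} with the exponent $s'=1-1/(2B')$. Since $\log K_0\asymp J$, we get
\begin{equation}\label{Wsize}
\E[WV]\le\lambda^{1-s'}\E[V^{s'}]\ll\frac{B'}{\sqrt J},\qquad\E[1-W]\ll B'e^{-B'},
\end{equation}
with implied constants independent of $C_0$. By the Cauchy--Schwarz inequality and \eqref{Vtilde},
\begin{equation}\label{loss}
\E[(1-W)\widetilde V]\ll\big((1+C_0)e^{-C_0}\big)^{1/2}\sigma^2.
\end{equation}

The weight $W$ depends only on the primes of degree at most $K_0\le K$. Conditioning as before, we deduce from \eqref{approx} that
\begin{align*}
\E[WS(N)T]&=r_\infty\E\Big[W\sum_{0\le k\le M}a(k)c_k\Big]+O(N^{-1})\\
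&=\frac{r_\infty}\pi\,\E\Big[W\int_I\psi(\theta)\beta_\theta|F_K(e^{i\theta})|^2d\theta\Big]+O(N^{-1}).
\end{align*}
If $W$ is replaced by $1$, the last main term is $\gg\sigma^2$ by Proposition \ref{propbarrier}. The effect of this replacement is controlled by \eqref{loss}. Fixing $C_0$ large enough, we conclude that
\begin{equation}\label{corr}
\E[WS(N)T]\gg\sigma^2.
\end{equation}

\subsection*{Return to the family}
Recall $G_W$ and $\Delta_W$ from \eqref{sandwich}. Each of
\[
T^2,\qquad T^4,\qquad G_WS(N)T,\qquad\Delta_W\big(S(N)^2+T^2\big)
\]
is a sum of $N^{O(1)}$ terms of the shape in Proposition \ref{proptwist}(a). The polynomials that occur have weight at most $N/L^2$ and height at most $e^{\sqrt N}$. By \eqref{ranges}, the family averages of these four quantities agree with their expectations up to $O(N^{-1})$. The last quantity is negligible in the model, and it bounds $|(W-G_W)S(N)T|$ pointwise. So \eqref{T2}, \eqref{T4} and \eqref{corr} hold in the family. Together with \eqref{twobounds} and \eqref{Wsize}, this gives
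\[
\av{WS(N)T}\gg\sigma^2,\qquad\av{WS(N)^2}\ll\sigma^2,\qquad\av{T^2}\ll\sigma^2,\qquad\av{T^4}\ll e^B\sigma^4.
\]

Let $\Lambda=C_1e^{B/2}\sigma$. By H\"older's inequality,
\[
\av{W|S(N)T|\,\ind_{|S(N)|>\Lambda}}\le\Lambda^{-1/2}\av{WS(N)^2}^{3/4}\av{T^4}^{1/4}\ll C_1^{-1/2}\sigma^2.
\]
If $C_1$ is a large enough absolute constant, it follows that $\langle|S(N)T|\ind_{|S(N)|\le\Lambda}\rangle\gg\sigma^2$. The Cauchy--Schwarz inequality then gives $\langle S(N)^2\ind_{|S(N)|\le\Lambda}\rangle\gg\sigma^2$. Hence, for $0<s\le1$,
\[
\av{|S(N)|^{2s}}\gg\Lambda^{2s-2}\sigma^2\gg e^{-B(1-s)}\Big(\frac B{\sqrt J}\Big)^s.
\]
The choice $B=\min(\sqrt J,1/(1-s))$ gives the lower bound in Theorem \ref{thm1}.

\section{Proof of Proposition \ref{propbarrier}}

We first reduce to a branching random walk. Use \eqref{fields} with $\rho=1$ and the intervals $I_j$ of Section \ref{seclow}. By \eqref{logF}, the partial sums of $x_j(\theta)$ and of $u_j(\theta)$ differ by $O(1)$. Therefore
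\[
\beta_\theta|F_K(e^{i\theta})|^2\asymp\Phi(\mathbf u(\theta)),\qquad\text{where }\Phi(x)=\beta(x)e^{x_1+\dots+x_J}.
\]
The functions $\Phi(x)$ and $\Phi(x)\Phi(x')$ are tame for the $\ell^1$ norms on $\R^J$ and $\R^{2J}$. By Lemma \ref{lemgauss}, we may replace $\mathbf u$ by $\mathbf g$ in both expectations.

The Gaussian pairs $(g_j(\theta),g_j(\theta'))$ are independent for different $j$. The angles $2\theta$, $2\theta'$ and $\theta+\theta'$ lie in $[\pi/2,3\pi/2]$. Partial summation thus shows that $g_j(\theta)$ and $g_j(\theta')$ have mean $O(e^{-j})$ and variance $2+O(e^{-j})$, and that their covariance is
\[
2\sum_{d\in I_j}\frac{\cos d(\theta-\theta')}d+O(e^{-j})=2\cdot\ind_{j\le m}+O\big(e^{-j}+e^{-|j-m|}\big).
\]
For $j\le m$ we used $|\theta-\theta'|\le e^{2-m}$ here. For $j>m$ we used partial summation and $|\theta-\theta'|>e^{1-m}$.

Let $(x,x')$ be a centered Gaussian vector whose coordinates have variance $2$, with $x_j=x_j'$ for $j\le m$, and with the $2J-m$ distinct coordinates independent. Its means and covariances differ from those of $(\mathbf g(\theta),\mathbf g(\theta'))$ by amounts whose absolute values have bounded sum. Interpolate linearly between the two sets of means $\mu_i$ and covariances $C_{ik}$. For a tame function $\Psi$, the Gaussian interpolation formula gives
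\[
\frac d{dt}\E[\Psi]=\sum_i\dot\mu_i\E[\partial_i\Psi]+\frac12\sum_{i,k}\dot C_{ik}\E[\partial_i\partial_k\Psi]=O(\E[\Psi]).
\]
So the two expectations in the proposition are comparable to $\E[\Phi(x)]$ and $\E[\Phi(x)\Phi(x')]$.

Multiplying the density of $N(0,2)$ by $e^x$ gives $e$ times the density of $N(2,2)$. Apply this to each of the distinct coordinates, and let $\widetilde\E$ denote the resulting expectation. Under it, $U_j=x_1+\dots+x_j-2j$ is a random walk as in Lemma \ref{lemballot}, and
\begin{equation}\label{tilt}
\E[\Phi(x)]=e^J\,\widetilde\E[\beta(x)],\qquad\E[\Phi(x)\Phi(x')]=e^{2J+m}\,\widetilde\E\big[e^{U_m}\beta(x)\beta(x')\big].
\end{equation}

We have $\beta(x)\le\min(1,\exp(B-\max_jU_j))$. Summing over unit ranges for the maximum, Lemma \ref{lemballot} gives $\widetilde\E[\beta(x)]\ll B/\sqrt J$. In the other direction, $\beta(x)\ge\frac14$ on the intersection of the events
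\[
\{U_j\le B-6\log j\text{ for all }j\le J\}\qquad\text{and}\qquad\{U_J\le-J^{1/3}\}.
\]
Their probabilities are $\gg B/\sqrt J$ and $\gg1$. Both are decreasing in the steps of the walk, so they are positively correlated by Harris's inequality. Thus $\widetilde\E[\beta(x)]\asymp\sigma^2$, which proves the first assertion.

For the second, note that both $\beta(x)$ and $\beta(x')$ are at most $\min(1,e^{B-h_m-U_m})$. Hence
\[
e^{U_m}\beta(x)\beta(x')\le\min(e^{U_m},e^{B-h_m})\,\beta(x)^{1/2}\beta(x')^{1/2}.
\]
Condition on the first $m$ steps. The last two factors are then independent and identically distributed. Since $\beta(x)\le\min(1,\exp(B-\max_{j\ge m}U_j))$, Lemma \ref{lemballot} shows that each has conditional mean
\[
\ll\frac{1+\max(B-U_m,0)}{\sqrt{J-m+1}}.
\]
This bound is trivial when $m=J$. Finally, for every real $v$,
\[
\min(e^v,e^{B-h_m})\big(1+\max(B-v,0)\big)^2\ll e^{B-h_m/2}.
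\]
It follows that $\widetilde\E[e^{U_m}\beta(x)\beta(x')]\ll e^{B-h_m/2}/(J-m+1)$. By \eqref{tilt}, this is the second assertion. \qed

\section{Proof of Proposition \ref{propfourth}}\label{secfourth}

We group terms by the size of their largest prime factor and use Parseval's identity on a slightly enlarged circle, as is done for low moments in \cite{H1} and \cite[Section 4]{SZ}. For $y=K,2K,4K,\dots$, put
\[
C_y(z)=c(z)\prod_{K<\deg P\le y}(1-X(P)z_P)=\sum_kC_{y,k}z^k.
\]
We have $C_{K,N}=0$ because $3M<N$. Also $C_{y,N}=\sum_kc_kR(N-k)$ once $y\ge2N$. The sum to be estimated is therefore $\sum_{y<2N}D_y$, where
\[
D_y=C_{2y,N}-C_{y,N}=\sum_{f\ne1}\frac{\mu(f)X(f)}{\sqrt{|f|}}\,C_{y,N-\deg f}.
\]
Here $f$ runs over square-free products of primes with degrees in $(y,2y]$.

Let $\rho=\exp(1/\max(y,M))$ and $\phi(z)=3e^4\sum_{y<k\le2y}z^k/k$. For each $d\ge1$, the sum of $3^{\omega(f)}\rho^{2d}/|f|$ over those $f$ of degree $d$ is at most the coefficient of $z^d$ in $e^{\phi(z)}-1$. Every coefficient of $\phi(z)^j$ is at most $(3e^4/y)\phi(1)^{j-1}$, and $\phi(1)\ll1$. So this sum is $\ll1/y$. Conditioning on the primes of degree at most $y$ and applying \eqref{bonami}, we obtain
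\begin{equation}\label{Dy}
\E[D_y^4]\ll\E\Big[\Big(\frac1y\sum_{d\ge1}\rho^{-2d}C_{y,N-d}^2\Big)^2\Big]\ll\frac{\rho^{-4N}}{y^2}\,\E\Big[\Big(\int_0^{2\pi}|C_y(\rho e^{i\theta})|^2d\theta\Big)^2\Big].
\end{equation}

Let $z=\rho e^{i\theta}$ and $z'=\rho e^{i\theta'}$. For each prime,
\[
\E\big[|1-X(P)z_P|^2|1-X(P)z_P'|^2\big]=1+\nu_P\big(|z_P|^2+|z_P'|^2+4\Re z_P\,\Re z_P'+|z_Pz_P'|^2\big).
\]
For $d\le y$ we have $\rho^{2d}=1+O(d/y)$. By \eqref{pnt}, the product of these expectations over $K<\deg P\le y$ is therefore
\[
\ll\exp\Big(2\sum_{K<d\le y}\frac{1+\cos d(\theta-\theta')+\cos d(\theta+\theta')}d\Big).
\]
This is always $\ll(y/K)^6$. By partial summation, it is $\ll(y/K)^2$ unless one of $\theta\pm\theta'$ lies within $1/K$ of a multiple of $2\pi$. On that exceptional set we use $2|c(z)c(z')|^2\le|c(z)|^4+|c(z')|^4$. Then \eqref{Dy} becomes
\[
\E[D_y^4]\ll\rho^{-4N}\bigg(\Big(\frac1K\int_0^{2\pi}|c(\rho e^{i\theta})|^2d\theta\Big)^2+\frac{(y/K)^4}{K^3}\int_0^{2\pi}|c(\rho e^{i\theta})|^4d\theta\bigg).
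\]

It remains to return to the unit circle. We have
\[
c(\rho e^{i\theta})=\sum_{j\ge0}\frac{(\log\rho)^j}{j!}\Big(-i\frac d{d\theta}\Big)^jc(e^{i\theta}).
\]
By Bernstein's inequality for trigonometric polynomials, the $L^2$ and $L^4$ norms of $c(\rho e^{i\theta})$ exceed those of $c(e^{i\theta})$ by a factor of at most $\rho^{3M}\le e^3$. Finally, summing over our values of $y$,
\[
\sum_{y<2N}\exp\Big(-\frac N{\max(y,M)}\Big)\ll1+Le^{-N/M}\ll1.
\]
Minkowski's inequality now gives the proposition, and this completes the proof of Theorem \ref{thm1}. \qed

\end{document}
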